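# Linear-size distance-approximating minors from a thick–thin decomposition of graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every edge-weighted planar or $K_h$-minor-free graph with $k$ terminals has a minor of size $O_h(k\,\varepsilon^{-4}\log^{11}(1/\varepsilon))$ that preserves all terminal distances within a factor $1+\varepsilon$. The dependence on $k$ is optimal. The bound does not depend on the edge lengths, which answers a question of Chang and Conroy. For arbitrary graphs and fixed $\varepsilon$, we improve the size from $O(k^4)$ to $k^{2+o(1)}$, matching the exponent of the known lower bound. Both results come from a graph analogue of the thick–thin construction of spanners on hyperbolic surfaces due to Kisfaludi-Bak and van Wordragen.

## 1. Introduction

Let $G$ be a connected undirected graph with positive edge lengths, and let $T$ be a set of $k$ vertices, called terminals. An *$\alpha$-distance-approximating minor* ($\alpha$-DAM) is an edge-weighted minor $G'$ of $G$ in which the terminals survive as distinct vertices and

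$$d_G(u,v)\le d_{G'}(u,v)\le \alpha\, d_G(u,v)\qquad\text{for all }u,v\in T.$$

The problem is to determine how small $G'$ can be made.

### Previous results

To my knowledge, the best previous bounds are the following.

**Planar and minor-free graphs.**

- Krauthgamer, Nguyen and Zondiner [KNZ] showed that planar graphs can require size $\Omega(k^2)$ for $\alpha=1$. Their example gives $\Omega(k/\varepsilon)$ for $\alpha=1+\varepsilon$ and $\varepsilon\ge 1/k$.
- Cheung, Goranci and Henzinger [CGH] gave $(1+\varepsilon)$-DAMs of size $\tilde O(k^2/\varepsilon^2)$ for planar graphs.
- Chang, Krauthgamer and Tan [CKT] called the improvement from quadratic to linear in $k$ "an outstanding question". They obtained size $k(\log k/\varepsilon)^{O(1)}$ for planar *emulators*, which are planar but need not be minors of $G$.
- Chang and Conroy [CC] obtained $(1+\varepsilon)$-DAMs of minor-free graphs of size $k\cdot\mathrm{poly}(\log k,\log\Phi,1/\varepsilon)$, where $\Phi$ is the ratio of the largest to the smallest edge length. They asked whether the dependence on $\Phi$ can be removed [CC, Remark 1.2]. No subquadratic bound independent of $\Phi$ was known for minors.

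**General graphs.**

- Size $O(k^4)$ suffices for $\alpha=1$ [KNZ]. This was also the best bound for $\alpha=1+\varepsilon$.
- Size $O(k^{2+2/q})$ suffices for $\alpha=2q-1$ [CGH].
- For $\alpha<2$, some graphs require $\Omega(k^2)$ non-terminals [CGH].

### New results

Throughout, $0<\varepsilon\le 1/2$ and logarithms are to base 2.

Our minors are of a restricted kind. A *$T$-reduction* of $G$ is a graph $G'$ with $T\subseteq V(G')\subseteq V(G)$ in which each edge is represented by a path of $G$ with the same endpoints and the same length. These paths must be internally disjoint, and their interiors must avoid $V(G')$. Thus $G'$ is a topological minor of $G$ with inherited lengths, and $d_{G'}\ge d_G$ automatically. Its *stretch* is the largest factor by which a terminal distance grows.

**Theorem 1.** Every $K_h$-minor-free graph with $k$ terminals has a $T$-reduction of stretch at most $1+\varepsilon$ with
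$$O_h\big(k\,\varepsilon^{-4}\log^{11}(1/\varepsilon)\big)$$
vertices and edges.

For planar graphs, this also removes the factor $\log^{O(1)}k$ from the emulator bound of [CKT].

**Theorem 2.** Let $G$ be any graph, let $D$ be a set of at most $p$ pairs of vertices ($p\ge4$), and let $T$ be the set of their endpoints. Then $G$ has a $T$-reduction $G'$ with
$$p\cdot(\varepsilon^{-1}\log p)^{O(\log\log p)}$$
vertices and edges such that $d_{G'}(u,v)\le(1+\varepsilon)d_G(u,v)$ for all $uv\in D$.

**Corollary 3.** Fix $\varepsilon$ and an integer $q\ge1$. Every graph with $k$ terminals has a $(2q-1)(1+\varepsilon)$-DAM with $k^{1+1/q+o(1)}$ vertices and edges. In particular, it has a $(1+\varepsilon)$-DAM of size $k^{2+o(1)}$.

*Proof.* The metric on $T$ has a $(2q-1)$-spanner with $O(k^{1+1/q})$ edges [ADDJS]. Apply Theorem 2 with these edges as $D$. ∎

By the lower bound of [CGH], the exponent 2 is optimal.

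### The idea

A closed hyperbolic surface of given genus has fixed area but unbounded diameter. Kisfaludi-Bak and van Wordragen [KW] nevertheless build spanners whose size does not depend on the diameter. They cross long thin collars with single edges, and they route through a net in the thick part, where an area argument bounds the size of the net.

The dependence on $\Phi$ is the corresponding obstacle for graphs, and we treat it in the same way.

- The role of area is played by the cycle rank.
- The *thin part* is a union $F$ of shortest paths that rarely meet one another. It has small cycle rank, so it can be kept whole, however long it is.
- A shortest path with many edges outside $F$ is *thick*. We show that every thick path passes close to a small net.

The essential estimate is quadratic, like the area of a disc. In a graph with $m$ edges, about $m/\tau^2$ net points serve all shortest paths that have $\tau$ edges outside $F$.

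Three other ideas are borrowed. The greedy choice of $F$ is in the spirit of path buying [BKMP]. The hierarchy in Section 4 follows Kogan and Parter's conversion of hopsets into distance preservers [KP]. Section 6 repeatedly sparsifies the regions of an $r$-division, which [CKT] and [CC] do to improve running time.

## 2. Preliminaries

Graphs are finite and simple. Graphs arising in the proofs may be disconnected, and a *pair* always consists of two vertices in the same component. We write $\ell(W)$ for the length of a walk $W$.

A $T$-reduction of a $T$-reduction is again a $T$-reduction. Passing to a reduction preserves $K_h$-minor-freeness and does not increase the number of edges. Isolated non-terminals can be deleted, so it suffices to bound the number of edges.

The *cycle rank* of a graph $H$ is
$$\rho(H)=|E(H)|-|V(H)|+\#\text{components of }H.$$
Adding an isolated vertex does not change it. Adding an edge increases it by 0 or 1.

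**Lemma 4.** If $T\subseteq V(H)$, then $H$ has a $T$-reduction of stretch 1 with at most $3(\rho(H)+|T|)$ edges.

*Proof.* Repeatedly delete non-terminals of degree at most 1 and suppress non-terminals of degree 2, adding the two edge lengths. If parallel edges arise, keep a shortest one. These operations preserve terminal distances and do not increase $\rho$.

Suppose $e$ edges and $s$ non-terminals remain. Then $3s\le 2e$ and $e\le\rho(H)+|T|+s$, which gives the bound. ∎

Number the edges of $G$ as $e_1,e_2,\dots$. Among the shortest $u$–$v$ paths, call the one minimizing $\sum_{e_j\in P}2^j$ *canonical*. It is unique, and its subpaths are canonical. Hence two canonical paths that both contain vertices $x$ and $y$ coincide between $x$ and $y$. In particular, their intersection is empty or a path. Two paths *meet* if they share a vertex.

**Lemma 5.** Let $Q_1,\dots,Q_t$ be canonical paths, and suppose $Q_j$ meets $c_j$ of the earlier ones. Then $\rho(\bigcup_jQ_j)\le\sum_jc_j$.

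*Proof.* The intersection of $Q_j$ with the union of the earlier paths consists of $c\le c_j$ disjoint subpaths. By inclusion–exclusion, adding $Q_j$ changes $|E|-|V|$ by $c-1$. It increases the number of components by at most 1. ∎

The union of the canonical paths between $k\ge2$ terminals therefore has cycle rank at most $k^4/8$. With Lemma 4, this recovers the bound of [KNZ]:

$$\text{there is a $T$-reduction of stretch 1 with at most $k^4$ edges.}\tag{1}$$

We use four published results.

**Fact A (hopsets; [HP, Theorem 1], see also [EN]).** Let $X$ be a weighted graph on $n$ vertices, let $\kappa\ge1$ be an integer, and let $0<\eta<1$. One can add $O(n^{1+1/(2^{\kappa+1}-1)})$ edges, each new edge $xy$ having length $d_X(x,y)$, so that every pair $u,v$ is joined by a path of length at most $(1+\eta)d_X(u,v)$ with $O(\kappa/\eta)^\kappa$ edges. The implied constants are absolute.

**Fact B (path separators; [AG]).** Every connected weighted $K_h$-minor-free graph on $n$ vertices has families of paths $\mathcal P_1,\mathcal P_2,\dots$, with $O_h(1)$ paths in total, such that:

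- each path of $\mathcal P_j$ is a shortest path in the graph left after deleting the vertices of $\mathcal P_1,\dots,\mathcal P_{j-1}$;
- deleting the vertices of all the paths leaves components with at most $n/2$ vertices.

**Fact C (portals; [Th, Lemma 3.4]).** Let $P$ be a shortest path in a weighted graph, let $a$ be a vertex in the same component, and let $0<\eta<1$. There are $O(1/\eta)$ vertices of $P$, the *portals* of $a$, such that for every $x\in P$ some portal $c$ satisfies
$$d(a,c)+d(c,x)\le(1+\eta)d(a,x).$$

**Fact D ($r$-divisions; [Fr], using the separator theorem of [AST]).** For $r\ge r_0(h)$, the edges of an $n$-vertex $K_h$-minor-free graph can be partitioned into subgraphs $R$, called regions, each with at most $r$ vertices, such that
$$\sum_R|\partial R|=O_h(n/\sqrt r).$$
Here $\partial R$ is the set of vertices of $R$ that also lie in another region.

## 3. The thick–thin decomposition

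In Sections 3 and 4, $G$ is a graph with $m\ge2$ edges and $L=\lceil\log(2m)\rceil$. Note that $G$ has at most $2m\le 2^L$ non-isolated vertices.

**Lemma 6 (thick–thin decomposition).** Let $\sigma\ge1$ be an integer and let $\tau=24\sigma$. There are a subgraph $F$ and vertex sets $A_0,\dots,A_L$ such that:

1. $\rho(F)\le m/24$.
2. $|A_i|\le \dfrac{6mL}{2^i\tau\sigma}$ for all $i$, and $A_L=\emptyset$.
3. If a canonical path $Q$ has at least $2^i\tau$ edges outside $F$, then some vertex of $Q$ is joined to $A_i$ by a path in $F$ of length at most $\ell(Q)$.

*Proof.* **The thin part.** Examine all canonical paths in order of nondecreasing length. Declare the current path a *corridor* if both of the following hold:

- it has at least $\tau$ edges that lie in no earlier corridor;
- it meets fewer than $\sigma$ earlier corridors.

Let $F$ be the union of the corridors. Each corridor contributes at least $\tau$ new edges, so there are $N\le m/\tau$ corridors. Lemma 5 gives $\rho(F)\le\sigma N\le m/24$.

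**Thick paths meet many corridors.** Suppose a canonical path $Q$ has at least $\tau$ edges outside $F$. Then $Q$ is not a corridor, although it satisfied the first condition when it was examined. So it meets at least $\sigma$ earlier corridors, all of length at most $\ell(Q)$.

Now suppose $Q$ has at least $2^i\tau$ edges outside $F$, and call such a canonical path *$i$-thick*. Cut $Q$ into $2^i$ consecutive edge-disjoint subpaths, each with at least $\tau$ edges outside $F$. Each subpath is canonical, so it meets at least $\sigma$ corridors of length at most $\ell(Q)$.

A corridor meeting three of these subpaths would contain the middle one, because its intersection with $Q$ is a path. This is impossible, since the middle subpath has an edge outside $F$. Therefore

$$\text{every $i$-thick path $Q$ meets at least $2^{i-1}\sigma$ corridors of length at most $\ell(Q)$.}\tag{2}$$

**The nets.** If there is no $i$-thick path, set $A_i=\emptyset$. This is the case for $i=L$, since $2^L>m$.

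Otherwise let $f=2^{i-1}\sigma/N$, which is at most 1 by (2). Sample $\lceil 2f^{-1}\ln(2m)\rceil\le 3L/f$ corridors independently and uniformly. For a fixed $i$-thick path, the probability of missing all the corridors in (2) is at most $(2m)^{-2}$. There are fewer than $(2m)^2$ such paths, so some sample works for all of them.

Let $A_i$ contain one endpoint of each sampled corridor. Then
$$|A_i|\le 3L/f\le 6mL/(2^i\tau\sigma).$$
For property 3, walk from $Q$ along a sampled corridor of length at most $\ell(Q)$ to its chosen endpoint. ∎

Fix also an integer $s\ge1$. Call a walk *$i$-cheap* if it uses at most
$$b_i=2^{i+1}s\tau$$
edges outside $F$. It may use any number of edges of $F$.

**Lemma 7 (routing through the net).** For every $i\in\{0,\dots,L\}$ and every pair $u,v$, there is a $u$–$v$ walk of length at most $(1+2/s)d_G(u,v)$ that is a concatenation of $i$-cheap walks, with every junction between consecutive walks lying in $A_i$.

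*Proof.* Cut the canonical $u$–$v$ path into consecutive blocks $B_1,\dots,B_{r+1}$. Each of the first $r$ blocks has exactly $2^is\tau$ edges outside $F$, and the last has fewer. If $r=0$, the path itself is $i$-cheap.

Otherwise, for each $j\le r$, cut $B_j$ into $s$ subpaths, each with $2^i\tau$ edges outside $F$. The shortest of these has length at most $\ell(B_j)/s$. By Lemma 6, it has a vertex $x_j$ joined to some $a_j\in A_i$ by a path in $F$ of length at most $\ell(B_j)/s$. Insert the excursion from $x_j$ to $a_j$ and back.

The excursions add at most $(2/s)d_G(u,v)$ to the length. Cut the resulting walk at $a_1,\dots,a_r$. The edges outside $F$ in any one piece come from at most two blocks, so each piece is $i$-cheap. ∎

## 4. Reducing the cycle rank

A route from Lemma 7 may consist of many cheap walks. We will replace most of them by connections that are shared between routes.

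**Definition.** The graph $G$ *has $(\lambda,\beta,\eta)$-shortcuts* if the following holds. Let $X$ be any weighted graph on a set $A\subseteq V(G)$ in which each edge $xy$ has length at least $d_G(x,y)$. Then there is a set $S$ of at most $\lambda|A|$ pairs of vertices of $G$, each pair $xy$ regarded as an edge of length $d_G(x,y)$, with this property: any $a,a'$ connected in $X$ are joined in $X\cup S$ by a walk of length at most $(1+\eta)d_X(a,a')$ that uses at most $\beta$ edges of $X$.

The pairs in $S$ may have endpoints outside $A$, and the walk may use any number of them.

**Lemma 8.** Let $0<\eta\le1/2$.

(a) Every $G$ has $(\lambda,\beta,\eta)$-shortcuts with $\lambda=O(1)$ and $\beta=(L/\eta)^{O(\log L)}$.

(b) Every $K_h$-minor-free $G$ has $(\lambda,0,\eta)$-shortcuts with $\lambda=O_h(L/\eta)$.

*Proof.* Isolated vertices of $G$ can be ignored, so assume $|V(G)|\le 2^L$.

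(a) Apply Fact A to $X$ with $\kappa=\lceil\log L\rceil$, and let $S$ consist of the added edges. Since $|A|\le2^L$, there are $O(|A|)$ of them. Replacing their lengths $d_X$ by $d_G$ can only shorten walks.

(b) This is the standard separator construction; see [Th, CGH, CC]. Apply Fact B to each component of $G$, and recurse on the remaining components until no vertex is left. Each separator path $P$ is a shortest path in a subgraph $G_P$, namely the current component minus the earlier families of its separator. The recursion has depth $O(L)$, so each vertex lies in $O_h(L)$ of the graphs $G_P$.

For each $P$ and each $a\in A$ connected to $P$ in $G_P$, take the portals of $a$ on $P$, computed in $G_P$. Put into $S$ the pair $ac$ for each such portal $c$. Also list all portals on $P$ in their order along $P$, and put consecutive pairs into $S$. Then $|S|=O_h(|A|L/\eta)$.

Let $Q$ be a shortest path of $G$ between $a,a'\in A$. Consider the first family in the recursion that meets $Q$, and let $x\in P\cap Q$ for a path $P$ of that family. Then $Q\subseteq G_P$. Let $c$ and $c'$ be the portals of $a$ and $a'$ that Fact C provides for $x$. The pairs in $S$ give a walk from $a$ through $c$ and $c'$ to $a'$ of length at most
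$$d_{G_P}(a,c)+d_P(c,x)+d_P(x,c')+d_{G_P}(c',a')\le(1+\eta)\ell(Q).$$
Finally, $\ell(Q)\le d_X(a,a')$. ∎

**Proposition 9.** Let $0<\delta\le1$ and $s=\lceil3(L+1)/\delta\rceil$. Suppose $G$ has $(\lambda,\beta,1/s)$-shortcuts, with $\lambda\ge1$. For every set $D$ of pairs there is a spanning subgraph $H$ such that $d_H(u,v)\le e^\delta d_G(u,v)$ for all $uv\in D$, and
$$\rho(H)\le \frac m{12}+O\big(\lambda(\beta+2)^2L^4\delta^{-2}\,|D|\big).$$

*Proof.* Apply Lemma 6 with
$$\sigma=\lceil 576(\beta+2)s\lambda L^2\rceil .$$

For $0\le i\le L$, define a graph $X_i$ on $A_i$. Join two distinct vertices if there is an $i$-cheap walk between them, and give this edge the length of a shortest such walk. Let $D_{i+1}$ be the set $S$ that the shortcut property provides for $X_i$, and put $D_0=D$. Thus $|D_{i+1}|\le\lambda|A_i|$ and $D_{L+1}=\emptyset$.

**Construction.** Start with $H=(V(G),E(F))$. For each $0\le i\le L$ and each $uv\in D_i$, take the walk $W$ from Lemma 7. If it is a single $i$-cheap walk, add it to $H$.

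Otherwise write $W=W_1W_2W_3$. Here $W_1$ is the first cheap walk and ends at $a\in A_i$, while $W_3$ is the last cheap walk and starts at $a'\in A_i$. The middle part $W_2$ is a possibly empty concatenation of cheap walks between vertices of $A_i$, so $d_{X_i}(a,a')\le\ell(W_2)$.

Choose an $a$–$a'$ walk in $X_i\cup D_{i+1}$ of length at most $(1+1/s)\ell(W_2)$ that uses at most $\beta$ edges of $X_i$. Add to $H$ the walks $W_1$ and $W_3$, together with the at most $\beta$ cheap walks that represent these edges of $X_i$.

**Stretch.** Each $uv\in D_i$ is now joined by a walk made of edges of $H$ and pairs of $D_{i+1}$. Counting each pair at its distance in $G$, this walk has length at most
$$(1+2/s)(1+1/s)\,d_G(u,v)\le e^{3/s}d_G(u,v).$$
Since $D_{L+1}=\emptyset$, downward induction on $i$ gives
$$d_H(u,v)\le e^{3(L+1-i)/s}d_G(u,v)\qquad\text{for all }uv\in D_i.$$
For $i=0$ the factor is at most $e^\delta$.

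**Cycle rank.** Each pair of $D_i$ adds at most $(\beta+2)b_i$ edges outside $F$. For $1\le i\le L$,
$$b_i|D_i|\le 2^{i+1}s\tau\cdot\lambda\cdot\frac{6mL}{2^{i-1}\tau\sigma}=\frac{24s\lambda Lm}{\sigma}.$$
Levels $1,\dots,L$ therefore add at most
$$\frac{24(\beta+2)s\lambda L^2m}{\sigma}\le \frac m{24}$$
edges in total. Level 0 adds at most
$$48(\beta+2)s\sigma|D|=O\big(\lambda(\beta+2)^2L^4\delta^{-2}|D|\big)$$
edges. Since $\rho(F)\le m/24$ and each added edge raises $\rho$ by at most 1, the bound follows. ∎

## 5. Bounds independent of the edge lengths

We prove Theorem 2 together with the following intermediate result.

**Proposition 10.** Every $K_h$-minor-free graph, connected or not, with $k\ge2$ terminals has a $T$-reduction of stretch at most $1+\varepsilon$ with $O_h(k\varepsilon^{-4}\log^{11}k)$ edges.

*Proof of Theorem 2 and Proposition 10.* In both cases let $k=|T|$. In Theorem 2 we have $k\le2p$, and we may assume $k\ge 2$.

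By (1), we may start with a graph that has at most $k^4$ edges. We perform $J=\lceil2\log k\rceil$ rounds with $\delta=\varepsilon/(4J)$, stopping early if fewer than two edges remain. The number of edges never increases, so $L=O(\log k)$ in every round.

*A round for Theorem 2.* Apply Proposition 9 to the current graph and the given set $D$, using Lemma 8(a). Then apply Lemma 4 to $H$. If the current graph has $m$ edges, the new graph has at most $m/4+B$ edges, where
$$B=p\cdot(\varepsilon^{-1}\log p)^{O(\log\log p)}.$$
The distances of the pairs in $D$ grow by a factor of at most $e^\delta$.

*A round for Proposition 10.* First apply Lemma 8(b) in the current graph with $A=T$ and $\eta=\delta$, where $X$ joins every terminal pair by an edge whose length is their distance. This gives a set $D$ of $O_h(kL/\delta)$ pairs that, used as edges, approximate all terminal distances within $1+\delta$.

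Apply Proposition 9 to this set $D$. By Lemma 8(b) we may take $\beta=0$ and $\lambda=O_h(L^2/\delta)$. Then apply Lemma 4 to $H$ with the terminal set $T$. Terminal distances grow by a factor of at most $e^{2\delta}$. The new graph has at most
$$\frac m4+O_h\Big(\frac{L^2}{\delta}\cdot\frac{L^4}{\delta^2}\cdot\frac{kL}{\delta}\Big)\le \frac m4+B$$
edges, where $B=O_h(k\varepsilon^{-4}\log^{11}k)$.

In both cases the final number of edges is at most $k^4/4^J+4B/3=O(B)$. The relevant distances grow by a total factor of at most $e^{2\delta J}=e^{\varepsilon/2}\le1+\varepsilon$. ∎

## 6. Linear size

The overhead in Proposition 10 depends only on the accuracy and the number of terminals. We can therefore shrink it by applying the proposition to small regions. A factor of $\log\Phi$ would not shrink in this way.

**Lemma 11.** There are constants $C=C(h)$ and $t_0=t_0(h)$ with the following property. Let $G$ be $K_h$-minor-free with $k$ terminals and $tk$ edges, where $t\ge t_0$ is real, and let $0<\delta\le1/2$. Then $G$ has a $T$-reduction of stretch at most $1+\delta$ with at most $Ck\delta^{-4}\log^{11}t$ edges.

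*Proof.* There are at most $2tk$ non-isolated vertices. Apply Fact D to the graph they span, with $r=\lceil t^2\rceil$. This gives $\sum_R|\partial R|=O_h(k)$.

Give each region the terminal set $T_R=\partial R\cup(T\cap V(R))$. Then $|T_R|\le r$ and
$$\sum_R|T_R|\le k+\sum_R|\partial R|=O_h(k).$$

By Proposition 10, each region $R$ has a $T_R$-reduction of stretch at most $1+\delta$ with $O_h(|T_R|\delta^{-4}\log^{11}t)$ edges. If $|T_R|\le1$, no edges are needed. Take the union of these reductions together with $T$, keeping a shortest edge from each set of parallel edges.

Distinct regions share only boundary vertices, and all boundary vertices are retained. So the union is a $T$-reduction of $G$, and it has the stated size.

A shortest path between two terminals splits into subpaths, each lying in one region $R$ and having both ends in $T_R$. Each subpath can be replaced by one that is at most $1+\delta$ times as long. ∎

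*Proof of Theorem 1.* Define
$$\delta(t)=\Big(\frac{2C\log^{11}t}{t}\Big)^{1/4},\qquad t^*=M\varepsilon^{-4}\log^{11}(1/\varepsilon),$$
where $M=M(h)$ is a large constant. Since $\log(1/\varepsilon)\ge1$, we have $t^*\ge M$ and $\log t^*\le(15+\log M)\log(1/\varepsilon)$. Hence
$$\delta(t^*)^4\le \frac{2C(15+\log M)^{11}}{M}\,\varepsilon^4.$$

Choose $M$, independently of $\varepsilon$, so large that:

- $t^*\ge t_0$;
- $\delta(t^*)\le\varepsilon/26$;
- the function $t^{1/8}\delta(t)$ is decreasing for $t\ge M$.

While the current graph has $tk$ edges with $t\ge t^*$, apply Lemma 11 with $\delta=\delta(t)$. This is allowed because $\delta(t)\le\delta(t^*)\le 1/2$. By the definition of $\delta(t)$, the new graph has at most $tk/2$ edges. So the process ends with a $T$-reduction that has fewer than $t^*k$ edges.

It remains to bound the stretch. List the values of $t$ that were used in reverse order, as $t^{(0)},t^{(1)},\dots$. Then $t^{(j)}\ge2^jt^*$, so $\delta(t^{(j)})\le2^{-j/8}\delta(t^*)$. Therefore
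$$\sum_j\delta(t^{(j)})\le\frac{\delta(t^*)}{1-2^{-1/8}}\le13\,\delta(t^*)\le\frac\varepsilon2 .$$
The total stretch is at most $e^{\varepsilon/2}\le1+\varepsilon$. ∎

## 7. What remains open

For minor-free graphs the dependence on $k$ is now tight. The optimal dependence on $\varepsilon$ lies between $\varepsilon^{-1}$ and $\varepsilon^{-4}\log^{11}(1/\varepsilon)$. For general graphs, we do not know whether $k^{2+o(1)}$ can be replaced by $O_\varepsilon(k^2)$. Our theorems concern size only; we do not claim the near-linear construction times of [CKT, CC].
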